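\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{Spectral invariants and maximal positive sets for Hamiltonian diffeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Humili\`ere, Le Roux and Seyfaddini expressed the spectral invariant $c(H)$ of an autonomous Hamiltonian on an aspherical surface as a minimax of the action over unlinked sets of fixed points. They asked whether their formula holds for time dependent Hamiltonians. We show that it does not, and we prove a formula that does: for every smooth Hamiltonian on a closed surface of positive genus, $c(H)$ is the minimax of the action over the maximal sets of fixed points whose braid is obtained from the trivial one by positive crossing changes. We also disprove the formula for the spectral norm conjectured by Le Calvez. For nondegenerate Hamiltonians one of its two inequalities is true: there is a torsion-low maximal isotopy on whose fixed points the oscillation of the action equals the spectral norm.
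\end{abstract}

\smallskip
\noindent\textbf{Keywords.} Hamiltonian diffeomorphism, Spectral invariant, Maximal isotopy, Linking number, Barcode.

\section{Introduction and definitions}

This article is about the dynamical meaning of spectral invariants on surfaces. These invariants, constructed by Viterbo \cite{V} and Schwarz \cite{Sc}, select for each Hamiltonian the action of one of its periodic orbits. Their definition is homological and does not say which orbit is selected. On surfaces one also has the theory of maximal isotopies and transverse foliations \cite{LC,BCL}, and one would like to recognize the selected action from the way the fixed points turn around each other.

Let $(M,\omega)$ be a closed connected symplectic surface of genus at least one, and write $S^1=\mathbb R/\mathbb Z$. A smooth function $H:S^1\times M\to\mathbb R$ generates an isotopy $(\phi_H^t)$, with the convention $\omega(X_H,\cdot)=-dH_t$. Let $\Orb(H)$ be the set of its contractible $1$-periodic orbits, which we identify with fixed points of $\phi^1_H$. A \emph{capping} of a loop $x$ is a smooth map $u$ from the closed unit disk $\mathbb D$ to $M$ with $u(e^{2\pi it})=x(t)$. The \emph{action} of $x$ is
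\[\A_H(x)=\int_0^1H_t(x(t))\,dt-\int_{\mathbb D}u^*\omega .\]
The \emph{spectral invariant} $c(H)$ is the level of action at which the fundamental class appears in Floer homology. The \emph{spectral norm} is $\gamma(H)=c(H)+c(\bar H)$, where $\bar H$ generates the inverse isotopy.

A subset of $\Orb(H)$ is \emph{unlinked} if it is fixed by some isotopy homotopic to $(\phi^t_H)_{t\in[0,1]}$ with fixed ends. Humili\`ere, Le Roux and Seyfaddini \cite{HLS} consider the unlinked sets all of whose points have rotation number $\le0$. Writing $\mathrm{mnus}(H)$ for the family of those that are maximal for inclusion, they set
\[\N(H)=\inf_{X\in\mathrm{mnus}(H)}\ \sup_{X}\A_H\]
and prove that $c(H)=\N(H)$ when $H$ is autonomous. They ask whether this holds for every $H$, and they leave open whether $\N$ is continuous \cite[Sections 1.1 and 1.2]{HLS}. They also record a conjecture of Le Calvez, according to which $\gamma(H)$ equals
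\[\mathcal L(H)=\inf\Big\{\sup_X\A_H-\inf_X\A_H:\ X\text{ is a maximal unlinked set}\Big\}.\]

An unlinked set ignores everything that is surrounded by one of its orbits. Such an orbit can be created by a change of $H$ that is uniformly small, and it can hide the orbit that carries the spectral invariant. This leads to a negative answer to all three problems (Examples \ref{Ex:N} and \ref{Ex:L}).

\begin{proposition}\label{P:negative}
On $M$, and also on the plane, there is a Hamiltonian with $\N(H)<c(H)$, and an autonomous Hamiltonian with $\mathcal L(H)<\gamma(H)$. The function $\N$ is not continuous for the $C^\infty$ topology.
\end{proposition}

Our main purpose is to solve the problem behind these questions, which is to find a dynamical formula for $c$. One has to allow orbits to turn around each other in one direction. Let us make this precise.

A \emph{braid} is a set of smooth contractible loops $S^1\to M$ such that $x(t)\ne y(t)$ for all $t$ and any two distinct members $x,y$. Every subset of $\Orb(H)$ is a braid. A \emph{coincidence} of two maps from an oriented surface to $M$ is a point where they agree. The \emph{degree} of an isolated coincidence is the local degree of the difference of the two maps in an oriented chart.

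\begin{definition}\label{D:positive}
A finite braid is \emph{positive} if its loops have cappings whose coincidences are all transverse and of degree $+1$, no three cappings agreeing at one point. An arbitrary braid is positive if its finite subsets are.
\end{definition}

In other words, a finite positive braid is obtained from the trivial braid by isotopies and positive crossing changes. By Zorn's lemma, every positive subset of $\Orb(H)$ lies in a maximal one. Here is the main result.

\begin{theorem}\label{T:main}
For every smooth Hamiltonian $H$ on $M$,
\[c(H)=\min\Big\{\sup_X\A_H:\ X\text{ is a maximal positive subset of }\Orb(H)\Big\}.\]
This holds for Floer homology over any field. In particular $c$ does not depend on the field.
\end{theorem}

The proof resembles a construction of Yan \cite{Y}. Her idea is that a maximal isotopy should be chosen with care: it is enlarged one point at a time, and only points of low torsion are admitted. The resulting \emph{torsion-low} maximal isotopies retain information that arbitrary ones lose. We build an optimal positive set in a similar way. Low torsion is exactly what allows a new strand to branch off an old one without a negative crossing. The same construction, completed by Yan's extension theorem, shows that one half of each conjectured formula is true.

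\begin{theorem}\label{T:isotopy}
Suppose that all fixed points of $\phi^1_H$ are nondegenerate. Then $\phi_H^1$ has a torsion-low maximal isotopy $I$, homotopic to $(\phi_H^t)$, such that
\[\max_{\Fix(I)}\A_H=c(H),\qquad \min_{\Fix(I)}\A_H=-c(\bar H).\]
In particular $\mathcal L(H)\le\gamma(H)$. Moreover $\N(H)\le c(H)$.
\end{theorem}

The main ingredient is the order in which the points are admitted. It is the order of decreasing length of their bars in the Floer barcode, and it works because of the following result. Generic Hamiltonians, bars and the linking number $\ell$ are defined in Section \ref{S:pre}.

\begin{theorem}\label{T:bars}
Let $H$ be generic, and let $a,b\in\Orb(H)$ be the two ends of a finite bar of its barcode over $\mathbb Q$. If $y$ is an end of a longer bar, finite or infinite, then $\ell(a,y)=\ell(b,y)$.
\end{theorem}

\begin{remark}
The closest earlier work is that of Connery-Grigg \cite{CG}, to whom the use of positive braids in this problem is due. He defines another invariant $c_{im}\ge c$ by allowing only those Floer cycles that lie in the image of a chain level PSS map. For nondegenerate Hamiltonians he expresses $c_{im}$ as a minimax over positive braids of orbits of top index. The inequality ``$\le$'' in Theorem \ref{T:main} and the method of Section \ref{S:cycles} are essentially his. Our contribution is the opposite inequality: no Floer cycle does better than a positive braid.

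The linking number has been used as a filtration on the tensor square of the Floer complex by Morabito \cite{Mo}. The proof of Theorem \ref{T:bars} imitates the exchange of two configurations between their crossings in Aubry--Mather theory \cite{Ban}. It uses branched double covers of the cylinder, as do \cite{AS,Se2}.
\end{remark}

\begin{remark}
We do not treat the sphere. On the plane we only prove Proposition \ref{P:negative}.
\end{remark}

The article is arranged as follows. Section \ref{S:pre} collects definitions and known results. In Section \ref{S:cycles} we attach Floer cycles and cocycles to braids. Theorem \ref{T:bars} is proved in Section \ref{S:bars}, Theorem \ref{T:main} in Section \ref{S:main}, and Theorem \ref{T:isotopy} in Section \ref{S:isotopy}. Section \ref{S:examples} contains the examples. Appendix \ref{S:appendix} constructs the chain homotopy on which Theorem \ref{T:bars} rests.

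\section{Preliminaries}\label{S:pre}

\subsection{Linking numbers and positive braids}

If $\{x,y\}$ is a braid with $x\ne y$, the \emph{linking number} $\ell(x,y)\in\mathbb Z$ is the algebraic number of coincidences of two cappings. It is symmetric, and it is independent of the cappings because $\pi_2(M)=0$. For loops in an embedded disk it is the usual linking number.

A finite subset of $\Orb(H)$ is unlinked if and only if its braid is trivial, that is, if it has cappings without coincidences. An arbitrary subset is unlinked if and only if its finite subsets are \cite[Section 2.1]{HLS}.

\begin{lemma}\label{L:braids}
Let $X$ be a finite positive braid, with cappings $(u_x)$ as in Definition \ref{D:positive}. Let $z\notin X$ be a loop such that $X\cup\{z\}$ is a braid.
\begin{itemize}
\item[i)] Subsets of $X$, and braids isotopic to $X$, are positive.
\item[ii)] The linking numbers in $X$ are nonnegative. If they all vanish, $X$ is trivial.
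\item[iii)] Suppose that a capping of $z$ has finitely many coincidences with the $u_x$, each of positive degree and involving a single $u_x$. Then $X\cup\{z\}$ is positive.
\item[iv)] If $z$ is $C^0$-close enough to some $x\in X$ and $\ell(z,x)\ge0$, then $X\cup\{z\}$ is positive.
\end{itemize}
\end{lemma}

\begin{proof}
For i), attach the isotopy to the cappings as a collar. Assertion ii) is clear. For iii), a coincidence of degree $k>0$ is replaced by $k$ transverse ones of degree $1$ through a modification in a small disk.

For iv), write $z=\exp_x\xi$. The winding number of $\xi$ in a trivialization of $u_x^*TM$ is $\ell(z,x)$. So $\xi$ extends to a section of $u_x^*TM$ whose zeros are transverse, positive, and away from the existing coincidences. For small $\varepsilon>0$, the map $\exp_{u_x}(\varepsilon\xi)$ and the cappings of $X$ satisfy Definition \ref{D:positive}. Scaling $\xi$ is an isotopy of braids, so i) applies.
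\end{proof}

\subsection{Torsion and torsion-low isotopies}

From here to the end of Section \ref{S:bars}, $H$ is nondegenerate, and we write $\Orb$ and $\A$ for $\Orb(H)$ and $\A_H$. Let $\mu(x)$ be the Conley--Zehnder index, normalized to be the Morse index when $H$ is a $C^2$-small Morse function. We define the \emph{torsion} of $x\in\Orb$ by
\[\ell(x,x)=\frac{1-\mu(x)}2 .\]
Let $\rho(x)$ be the rotation number of the linearized flow in the trivialization given by a capping. Then $\rho(x)=\ell(x,x)$ if $\mu(x)$ is odd, and $|\rho(x)-\ell(x,x)|<\frac12$ if $\mu(x)$ is even. In particular $\rho(x)\in(-1,0)$ if $\mu(x)=2$, and $\rho(x)\in(0,1)$ if $\mu(x)=0$.

For an isotopy $I$ homotopic to $(\phi^t_H)$, let $\Fix(I)\subset\Orb$ be the set of points that it fixes at all times. The isotopy is \emph{maximal} if $\Fix(I)$ is a maximal unlinked set. In the nondegenerate case, it is \emph{torsion-low} if and only if $|\rho|<1$ on $\Fix(I)$ \cite{Y}. We will use the following case of \cite[Theorem 5.1]{Y}.

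\begin{theorem}[Yan]\label{T:Yan}
Let $W\subset\Orb$ be a nonempty unlinked set on which $|\rho|<1$. Then there is a torsion-low maximal isotopy $I$, homotopic to $(\phi^t_H)$, with $W\subset\Fix(I)$.
\end{theorem}

\subsection{The Floer complex and the spectral invariant}\label{S:Floer}

We refer to \cite{PSS,Sc,MS} for this subsection, and to \cite{FH} for orientations. Fix a regular loop $(J_t)$ of compatible almost complex structures. A \emph{Floer trajectory} from $z$ to $z'$ is a solution $u:\mathbb R\times S^1\to M$ of
\[\partial_su+J_t(\partial_tu-X_H)=0\]
that tends to $z$ as $s\to-\infty$ and to $z'$ as $s\to+\infty$. We write $z\succeq z'$ if $z=z'$ or if a chain of Floer trajectories leads from $z$ to $z'$. Both $\A$ and $\mu$ decrease strictly along nonconstant trajectories.

The Floer complex $(C,\partial)$ has basis $\Orb$, is graded by $\mu$, and is defined over $\mathbb Z$. Its homology is $H_*(M)$. A \emph{fundamental cycle} is a cycle representing $[M]$. A \emph{fundamental cocycle} is a cocycle of degree $2$ with value $1$ on $[M]$. The \emph{support} of a chain or cochain is the set of orbits with nonzero coefficient. The support of a fundamental cycle always meets the support of a fundamental cocycle.

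The \emph{action} of a chain is the largest action on its support. For a field $\mathbb F$, the number $c_{\mathbb F}(H)$ is the least action of a fundamental cycle over $\mathbb F$. The same definition for the class of a point gives $-c_{\mathbb F}(\bar H)$. One has $|c_{\mathbb F}(H)-c_{\mathbb F}(H')|\le\|H-H'\|_\infty$, and this extends $c_{\mathbb F}$ to all Hamiltonians.

Let $S$ be a Riemann surface with cylindrical ends. \emph{Floer data} on $S$ consist of a $1$-form $K$ with values in $C^\infty(M)$ and a family $J$ of compatible almost complex structures parametrized by $S$, equal to $H_t\,dt$ and $J_t$ on the ends. A \emph{solution} is a map $u:S\to M$ of finite energy with $(du-X_K(u))^{0,1}=0$. If $S$ is connected, the coincidences of two distinct solutions are isolated and of positive degree, by the similarity principle.

\begin{remark}\label{R:symmetry}
Replacing $(\omega,H,J_t)$ by $(-\omega,-H,-J_t)$ preserves the orbits and the unlinked sets. It changes the signs of $\A$ and $\ell$, replaces $\mu$ by $2-\mu$, and replaces $C$ by its dual.
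\end{remark}

\subsection{Positive homotopies}

Let $Y\subset\Orb$ and $z,z'\in\Orb$. We write $z\to_Yz'$ if there is a homotopy of loops $(z_s)_{s\in[0,1]}$ from $z$ to $z'$ such that
\begin{itemize}
\item[-] for every $y\in Y$, the coincidences $z_s(t)=y(t)$ with $0<s<1$ are finite in number and of positive degree for the orientation $ds\wedge dt$;
\item[-] if $z\in Y$, then $\ell(z_s,z)\ge\ell(z,z)$ for $s>0$ close to $0$;
\item[-] if $z'\in Y$, then $\ell(z_s,z')\le\ell(z',z')$ for $s<1$ close to $1$.
\end{itemize}

\begin{lemma}\label{L:arrow}
This relation has the following properties.
\begin{itemize}
\item[i)] If there is a nonconstant Floer trajectory from $z$ to $z'$, then $z\to_Yz'$ for every $Y$.
\item[ii)] It persists when $Y$ is replaced by a subset. If $z\to_Yz'\to_Yz''$ and $z'\notin Y$, then $z\to_Yz''$.
\item[iii)] If $z\to_Yz'$, then $\ell(z,y)\le\ell(z',y)$ for all $y\in Y$. If these are all equalities and $z,z'\notin Y$, then $z'\to_Yz$.
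\item[iv)] Suppose that $z\to_Yz'$, that $z'\notin Y$, and that $Y\cup\{z\}$ is positive. If $z\notin Y$ or $\mu(z)\le2$, then $Y\cup\{z'\}$ is positive.
\end{itemize}
\end{lemma}

\begin{proof}
i) The map $(s,t)\mapsto y(t)$ is also a Floer trajectory, so the coincidences are isolated and positive. A nonconstant trajectory approaches each of its limits along a nowhere vanishing eigenfunction of the asymptotic operator \cite{Si}. Hence the coincidences are finite in number. By \cite[Section 3]{HWZ}, the eigenfunctions along which a trajectory can leave an orbit $x$ have winding number at least $(1-\mu(x))/2$. Those along which it can arrive have winding number at most $(1-\mu(x))/2$.

Assertion ii) is clear. For iii), $\ell(z_s,y)$ increases at each coincidence. If there are none, the homotopy can be reversed.

iv) We first check that $Y\cup\{z_s\}$ is positive for small $s>0$. If $z\notin Y$, this is Lemma \ref{L:braids} i). If $z\in Y$ and $\mu(z)\le2$, the integer $\ell(z_s,z)$ is at least $-\frac12$, and Lemma \ref{L:braids} iv) applies. Now attach the rest of the homotopy to the capping of $z_s$, attach constant collars to the other cappings, and use Lemma \ref{L:braids} iii).
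\end{proof}

In particular,
\begin{equation}\label{E:monotone}
z\succeq z'\quad\Longrightarrow\quad \ell(z,y)\le\ell(z',y)\ \text{ for all }y\in\Orb .
\end{equation}

\subsection{The barcode}\label{S:barcode}

We call $H$ \emph{generic} if it is nondegenerate and if the sum $\A(x)+\A(y)$ determines the unordered pair $\{x,y\}$, the case $x=y$ included. Then the actions are distinct, and so are their positive differences. A nondegenerate Hamiltonian can be made generic without changing $\Orb$ or $\mu$, by adding a $C^\infty$-small function that is constant near the graph of each orbit.

Let $H$ be generic, and take coefficients in $\mathbb Q$. We recall how the barcode \cite{Bar,UZ} is obtained by successive cancellations. We will get complexes $(C_j,\partial_j)$ with bases
\[Y_0\subset Y_1\subset\dots\subset Y_m=\Orb,\qquad Y_j=Y_{j-1}\sqcup\{a_j,b_j\},\]
where $C_m=C$ and $\partial_0=0$. Suppose that $C_j$ has been constructed and that $\partial_j\neq0$. Among the pairs with $\langle\partial_jb,a\rangle\ne0$, let $(a_j,b_j)$ be the one for which $\A(b)-\A(a)$ is least, and put $\kappa_j=\langle\partial_jb_j,a_j\rangle$. For $z,z'\in Y_{j-1}$ set
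\begin{equation}\label{E:cancel}
\langle\partial_{j-1}z,z'\rangle=\langle\partial_jz,z'\rangle-\kappa_j^{-1}\langle\partial_jz,a_j\rangle\langle\partial_jb_j,z'\rangle .
\end{equation}
Define $\iota_j:C_{j-1}\to C_j$ and $p_j:C_j\to C_{j-1}$, for $z\in Y_{j-1}$, by
\begin{equation}\label{E:maps}
\begin{gathered}
\iota_j(z)=z-\kappa_j^{-1}\langle\partial_jz,a_j\rangle\, b_j,\\
p_j(z)=z,\qquad p_j(b_j)=0,\qquad p_j(a_j)=a_j-\kappa_j^{-1}\partial_jb_j .
\end{gathered}
\end{equation}
These are chain maps, $p_j\iota_j$ is the identity, and $\ker p_j$ is the acyclic complex spanned by $b_j$ and $\partial_jb_j$. By the choice of $(a_j,b_j)$, for $z\in Y_{j-1}$,
\begin{equation}\label{E:shortest}
\langle\partial_jz,a_j\rangle\ne0\ \Rightarrow\ \A(z)>\A(b_j),\qquad
\langle\partial_jb_j,z\rangle\ne0\ \Rightarrow\ \A(z)<\A(a_j).
\end{equation}
So every nonzero entry of $\partial_{j-1}$ lowers the action by more than $\A(b_j)-\A(a_j)$.

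The pairs $(a_j,b_j)$ are the ends of the \emph{finite bars}. Their \emph{lengths} $\A(b_j)-\A(a_j)$ decrease strictly with $j$. The points of $Y_0$ are the ends of the \emph{infinite bars}. For $y\in Y_0$ and $1\le j\le m$, put
\[\hat y=\iota_m\cdots\iota_1(y),\qquad \hat b_j=\iota_m\cdots\iota_{j+1}(b_j),\qquad \hat a_j=\kappa_j^{-1}\partial\hat b_j,\qquad \theta_y=\langle p_1\cdots p_m(\cdot),y\rangle .\]
For every $z\in\Orb$, the chain $\hat z$ is $z$ plus orbits of smaller action. So these chains form a basis of $C$. For $y\in Y_0$, the chain $\hat y$ is a cycle, $\theta_y$ is a cocycle supported in $\{\A\ge\A(y)\}$, and $\theta_y(\hat y)=1$.

Since $C_0\cong H_*(M;\mathbb Q)$, the set $Y_0$ contains exactly one orbit $y_+$ of index $2$ and one orbit $y_-$ of index $0$. Up to nonzero factors, $\hat y_+$ is a fundamental cycle and $\theta_{y_+}$ is a fundamental cocycle. The same holds in degree $0$ for the class of a point. It follows that
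\begin{equation}\label{E:carriers}
c_{\mathbb Q}(H)=\A(y_+),\qquad -c_{\mathbb Q}(\bar H)=\A(y_-).
\end{equation}

\section{The cycles and cocycles attached to a braid}\label{S:cycles}

In both propositions below we choose Floer data for which some given cappings are solutions. All other solutions must then cross them positively.

\begin{proposition}\label{P:cycle}
Let $X\subset\Orb$ be positive. There is a fundamental cycle over $\mathbb Z$ such that, for every $w$ in its support, there is $w'\succeq w$ for which $X\cup\{w'\}$ is positive.
\end{proposition}

\begin{proof}
Choose cappings $(u_x)_{x\in X}$ as in Definition \ref{D:positive}. After an isotopy, we can assume that $u_x(e^{2\pi(s+it)})=x(t)$ near $\partial\mathbb D$, and we extend $u_x$ to $\mathbb C$ by this formula. Since $\mathrm{GL}^+(2,\mathbb R)$ is connected, we can also assume that near each coincidence the two cappings involved are holomorphic for a fixed complex structure $J_*$ on $M$.

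There are Floer data on $\mathbb C$ for which all the $u_x$ are solutions. Indeed, near the double points of their graphs in $\mathbb C\times M$ we take $K=0$ and $J=J_*$. Elsewhere the graphs are disjoint, and the equation is an affine condition on $X_K$ along them, so a partition of unity applies.

Approximate these data by regular ones. For each regular choice, the count of rigid solutions is a fundamental cycle over $\mathbb Z$ \cite{PSS}. After passing to a subsequence, these cycles have the same support, and we take one of them. Let $w$ be in the support. By compactness there is a solution $u$ for the original data whose limit $w'$ satisfies $w'\succeq w$.

If $w'\in X$ we are done. Otherwise $u$ has finitely many coincidences with the $u_x$, all of positive degree. If its graph goes through a double point, then $u$ is holomorphic nearby. Adding a small constant there, with a cutoff, moves it off the double point and keeps the coincidences positive. We conclude by Lemma \ref{L:braids} iii).
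\end{proof}

\begin{proposition}\label{P:cocycle}
Let $W\subset\Orb$ be unlinked and let $z\in W$. There is a fundamental cocycle over $\mathbb Z$ such that every $w$ in its support satisfies one of the following conditions:
\begin{itemize}
\item[i)] $w\succeq z$;
\item[ii)] $\ell(w,z)\le-1$, and $\ell(w,x)\le0$ for all $x\in W$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S$ be the cylinder $\mathbb R\times S^1$ completed by a point $\infty$ at $s=+\infty$. As $W$ is unlinked, there are maps $u_x:S\to M$, $x\in W$, without coincidences, with $u_x(s,t)=x(t)$ for $s\le0$. Choose Floer data for which they are solutions. For regular data, the count of rigid solutions with $u(\infty)=u_z(\infty)$ is a fundamental cocycle over $\mathbb Z$ \cite{PSS}. As before, we obtain such a cocycle with the following property. For each $w$ in its support, there is a solution $u$ for the original data, with $u(\infty)=u_z(\infty)$, whose limit $w'$ satisfies $w\succeq w'$.

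If $w'=z$ we have i). Suppose that $w'\neq z$. The orientation of $S$ is opposite to that of a capping disk. So for $x\in W\setminus\{w'\}$, the number $-\ell(w',x)$ is the sum of the degrees of the coincidences of $u$ and $u_x$. Since $u$ and $u_z$ agree at $\infty$, we get $\ell(w',z)\le-1$. Hence $w'\notin W$, and $\ell(w',x)\le0$ for all $x\in W$. Now ii) follows from \eqref{E:monotone}.
\end{proof}

\section{The linking numbers of the ends of a bar}\label{S:bars}

In this section $H$ is generic and the coefficients are rational. We give $C\otimes C$ the product differential, still written $\partial$, and we give $x\otimes y$ the action $\A(x)+\A(y)$. Let $\tau(x\otimes y)=(-1)^{\mu(x)\mu(y)}y\otimes x$. We will deduce Theorem \ref{T:bars} from the following proposition, which is proved in Appendix \ref{S:appendix}.

\begin{proposition}\label{P:homotopy}
There are linear maps $L,Q,B$ of $C\otimes C$ such that
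\begin{equation}\label{E:homotopy}
L\partial-\partial L=\pm\,\partial Q\pm Q\partial\pm B,
\end{equation}
with signs depending only on the degree, and such that
\begin{itemize}
\item[i)] $L$ is diagonal in the basis $(x\otimes y)$, and $L(x\otimes y)=\ell(x,y)\,x\otimes y$ if $x\ne y$;
\item[ii)] the action of $Q(x\otimes y)$ is at most $\A(x)+\A(y)$, and is strictly smaller if $x\ne y$;
\item[iii)] $\tau B=B$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:bars}]
We have $a=a_j$, $b=b_j$ and $y\in Y_{j-1}$ for some $j$. Put
\[\alpha=\A(a)+\A(y),\qquad \beta=\A(b)+\A(y).\]
For $v\in C\otimes C$, let $\chi(v)$ be the coefficient of $\hat a\otimes\hat y$ in $v-\tau v$, in the basis $(\hat x\otimes\hat x')$. Then $\chi B=0$, and $\chi$ vanishes on chains of action $<\alpha$.

We claim that $\chi\partial$ vanishes on chains of action $<\beta$. Up to the order of the factors, the only basis elements on which it can be nonzero are $\hat b\otimes\hat y$ and, if $y=a_i$, the element $\hat a\otimes\hat b_i$. The first has action $\beta$. The second has action greater than $\beta$, because the bar $(a_i,b_i)$ is longer than $(a,b)$. This proves the claim.

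Let $v=\hat b\otimes\hat y$. It equals $b\otimes y$ plus terms of action $<\beta$. We have
\[\partial v=\kappa_j\,\hat a\otimes\hat y\pm\hat b\otimes\partial\hat y .\]
The last term vanishes unless $y=b_i$. In that case its action is $<\alpha$, again because $(a_i,b_i)$ is the longer bar. So $\partial v$ equals $\kappa_j\,a\otimes y$ plus terms of action $<\alpha$. As $a\ne y$, we get $\chi(\partial v)=\kappa_j$.

By ii), $Qv$ has action $<\beta$ and $Q\partial v$ has action $<\alpha$. Therefore $\chi$ kills each term of the right side of \eqref{E:homotopy} applied to $v$. By i), the chain $L\partial v-\ell(a,y)\partial v$ has action $<\alpha$, and $Lv-\ell(b,y)v$ has action $<\beta$. Hence
\[0=\chi(L\partial v)-\chi(\partial Lv)=\kappa_j\big(\ell(a,y)-\ell(b,y)\big).\qedhere\]
\end{proof}

The cancellation of a bar runs backwards along its trajectories. Theorem \ref{T:bars} says that this creates no negative crossing with the orbits that remain.

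\begin{lemma}\label{L:reduced}
Let $1\le j\le m$. If $\langle\partial_jz,z'\rangle\ne0$, then $z\to_{Y_j}z'$. Moreover $a_j\to_{Y_{j-1}}b_j$.
\end{lemma}

\begin{proof}
We argue by descending induction. For $j=m$ the first statement is Lemma \ref{L:arrow} i). Suppose that it holds for $j$. Then $b_j\to_{Y_{j-1}}a_j$. By Theorem \ref{T:bars} and Lemma \ref{L:arrow} iii), $a_j\to_{Y_{j-1}}b_j$. Now let $\langle\partial_{j-1}z,z'\rangle\ne0$. By \eqref{E:cancel}, either $z\to_{Y_j}z'$, or
\[z\to_{Y_{j-1}}a_j\to_{Y_{j-1}}b_j\to_{Y_{j-1}}z' .\]
In both cases $z\to_{Y_{j-1}}z'$, by Lemma \ref{L:arrow} ii).
\end{proof}

\begin{lemma}\label{L:parent}
Let $y\in Y_0$.
\begin{itemize}
\item[i)] Every $z\ne y$ in $\supp\hat y$ is some $b_j$, and there is $z'\in Y_{j-1}\cap\supp\hat y$ with $z'\to_{Y_{j-1}}z$.
\item[ii)] Every $z\ne y$ in $\supp\theta_y$ is some $a_j$, and there is $z'\in Y_{j-1}\cap\supp\theta_y$ with $z\to_{Y_{j-1}}z'$.
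\end{itemize}
\end{lemma}

In both cases we call $z'$ a \emph{parent} of $z$.

\begin{proof}
By \eqref{E:maps}, applying $\iota_j$ to a chain preserves its coefficients on $Y_{j-1}$ and adds a multiple of $b_j$. This multiple vanishes unless $\langle\partial_jz',a_j\rangle\ne0$ for some $z'$ in the support. Lemma \ref{L:reduced} then gives $z'\to_{Y_{j-1}}a_j\to_{Y_{j-1}}b_j$.

Likewise, composing a cochain with $p_j$ preserves its values on $Y_{j-1}$ and gives the value $0$ at $b_j$. The value at $a_j$ vanishes unless $\langle\partial_jb_j,z'\rangle\ne0$ for some $z'$ in the support. Then $a_j\to_{Y_{j-1}}b_j\to_{Y_{j-1}}z'$.
\end{proof}

\section{The existence of an optimal positive set}\label{S:main}

We first deduce Theorem \ref{T:main} from the following proposition, and then prove the proposition.

\begin{proposition}\label{P:generic}
Let $H$ be generic and let $X_+=\supp\hat y_+$.
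\begin{itemize}
\item[i)] The set $X_+$ is positive, and $\max_{X_+}\A=\A(y_+)$.
\item[ii)] If $z\in\Orb$ and $\A(z)>\A(y_+)$, then $\ell(x,z)\le-1$ for some $x\in X_+$.
\item[iii)] $c_{\mathbb F}(H)=\A(y_+)$ for every field $\mathbb F$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:main}]
By iii) and continuity, $c_{\mathbb F}$ does not depend on $\mathbb F$, and we write $c$ for it. Let $H$ be any Hamiltonian. The set $\Orb(H)$ is compact and $\A_H$ is continuous on it. Given a finite set $F\subset\Orb(H)$, we can approximate $H$ in the $C^\infty$ topology by generic Hamiltonians that keep the loops of $F$ as orbits. To do so, make these orbits nondegenerate by adding a function that vanishes to second order along them, perturb away from them, and adjust the actions.

Let $X$ be a maximal positive subset of $\Orb(H)$. We show that $\sup_X\A_H\ge c(H)$. For a finite set $F\subset X$, put
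\[E_F=\{z\in\Orb(H):\ \A_H(z)\ge c(H)\text{ and }F\cup\{z\}\text{ is positive}\}.\]
Note that if loops $z_n$ converge to $z\in\Orb(H)$ and each $F\cup\{z_n\}$ is positive, then so is $F\cup\{z\}$. This is obvious when $z\in F$, and follows from isotopy invariance otherwise. In particular $E_F$ is compact. Take generic $H_n\to H$ with $F\subset\Orb(H_n)$. The cycle of Proposition \ref{P:cycle} has action at least $c(H_n)$. So there is $z_n\in\Orb(H_n)$ with $\A_{H_n}(z_n)\ge c(H_n)$ and $F\cup\{z_n\}$ positive. Any limit point of $(z_n)$ belongs to $E_F$. Thus the sets $E_F$ are nonempty, and they decrease as $F$ grows, so they have a common point $z$. Then $X\cup\{z\}$ is positive, and $z\in X$ by maximality.

We now find a maximal positive set on which $\A_H\le c(H)$. Let $(z_k)$ be a dense sequence in $\Orb(H)$, and take generic $H_n\to H$ with $z_1,\dots,z_n\in\Orb(H_n)$. Let $X_n$ be the set $X_+$ associated to $H_n$. After passing to a subsequence, $X_n$ converges in the Hausdorff topology to a compact set $X_\infty\subset\Orb(H)$. This set is positive, and $\A_H\le c(H)$ on it.

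Suppose that $\A_H(z_k)>c(H)$. For large $n$, assertion ii) gives $x_n\in X_n$ with $\ell(x_n,z_k)\le-1$. A limit point $x\in X_\infty$ of $(x_n)$ differs from $z_k$, since its action is smaller. So $\ell(x,z_k)\le-1$. A second passage to the limit shows that every $z\in\Orb(H)$ with $\A_H(z)>c(H)$ has negative linking number with a point of $X_\infty$. Therefore $\A_H\le c(H)$ on every maximal positive set containing $X_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:generic}]
i) The statement on actions was seen in Section \ref{S:barcode}. We show by induction that $X_+\cap Y_j$ is positive. For $j=0$ this set is $\{y_+\}$. At step $j$ it can only gain the point $b_j$. In that case $b_j$ has a parent $z'\in X_+\cap Y_{j-1}$, and $z'\to_{X_+\cap Y_{j-1}}b_j$. The torsion of $z'$ is $-\frac12$, because $\mu(z')=2$. So Lemma \ref{L:arrow} iv) applies.

ii) Apply Proposition \ref{P:cocycle} with $W=\{z\}$. The support of the cocycle contains some $x\in X_+$. We cannot have $x\succeq z$, since $\A(x)<\A(z)$. Hence $\ell(x,z)\le-1$.

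iii) By i) and ii), a maximal positive set containing $X_+$ lies in $\{\A\le\A(y_+)\}$. Proposition \ref{P:cycle}, applied to this set, gives a fundamental cycle over $\mathbb Z$ of action at most $\A(y_+)$. So $c_{\mathbb F}(H)\le\A(y_+)$.

Let $\theta$ be the multiple of $\theta_{y_+}$ that is a fundamental cocycle. It is supported in $\{\A\ge\A(y_+)\}$. To obtain the opposite inequality over every field, it is enough to show that $\theta$ takes integer values on $\Orb$.

We claim that $\ell(z,x)<0$ for all $z,x\in\supp\theta$. This is true for $z=x$, since the index is $2$. Suppose that it is true on $Y_{j-1}\cap\supp\theta$, and let $a_j\in\supp\theta$ have the parent $z'$. For $x\in Y_{j-1}\cap\supp\theta$, Lemma \ref{L:arrow} iii) gives $\ell(a_j,x)\le\ell(z',x)<0$. The claim follows by induction.

Fix $x\in\supp\theta$. Let $\xi$ and $\theta'$ be the integral cycle and cocycle that Propositions \ref{P:cycle} and \ref{P:cocycle} attach to $\{x\}$. By \eqref{E:monotone}, every $w\in\supp\xi$ satisfies $\ell(w,x)\ge-\frac12$, so $w=x$ or $\ell(w,x)\ge0$. Similarly, every $w\in\supp\theta'$ satisfies $\ell(w,x)<0$. Thus $\supp\xi$ meets each of $\supp\theta$ and $\supp\theta'$ only at $x$. Since $\theta(\xi)=\theta'(\xi)=1$, we conclude that $\theta(x)=\theta'(x)\in\mathbb Z$.
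\end{proof}

\section{The existence of an optimal torsion-low maximal isotopy}\label{S:isotopy}

We will build an unlinked set $W$ of orbits of index $0$ or $2$ such that every unlinked extension of $W$ has its actions in $[-c(\bar H),c(H)]$. Theorem \ref{T:Yan} then completes the construction. In the next two lemmas $H$ is generic.

\begin{lemma}\label{L:block}
Let $W\subset\Orb$ be unlinked. Suppose that each point of $X_+\setminus W$ has positive linking number with some point of $W$. If $W\cup\{z\}$ is unlinked, then $\A(z)\le c(H)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{P:cocycle} to $W\cup\{z\}$ and $z$. The support of the cocycle contains some $w\in X_+$. Condition ii) cannot hold for $w$. If $w\notin W$, this is our hypothesis. If $w\in W$, then $\ell(w,z)$ is $0$ or $-\frac12$. So $w\succeq z$, and $\A(z)\le\A(w)\le c(H)$.
\end{proof}

\begin{lemma}\label{L:carriers}
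The set $\{y_+,y_-\}$ is unlinked.
\end{lemma}

\begin{proof}
Apply Proposition \ref{P:cycle} to $\{y_-\}$. We get $w\in\supp\theta_{y_+}$ and $w'\succeq w$ such that $\{y_-,w'\}$ is positive. Go from $w'$ to $w$ along Floer trajectories, and then from $w$ to $y_+$ through successive parents. Each step is a relation $\to_{\{y_-\}}$. All the orbits met have index at least $2$, so none of them is $y_-$. By Lemma \ref{L:arrow} iv), the set $\{y_+,y_-\}$ is positive, and $\ell(y_+,y_-)\ge0$. The symmetry of Remark \ref{R:symmetry} exchanges $y_+$ and $y_-$ and gives $\ell(y_+,y_-)\le0$. We conclude by Lemma \ref{L:braids} ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:isotopy}]
Suppose first that $H$ is generic, and put $X_-=\supp\theta_{y_-}$. The symmetry of Remark \ref{R:symmetry} exchanges $X_+$ and $X_-$. Start with $W_0=\{y_+,y_-\}$. For each $j\ge1$, the pair $\{a_j,b_j\}$ contains at most one point $z$ of $X_+\cup X_-$, because these points have even index. If there is such a point and $W_{j-1}\cup\{z\}$ is unlinked, let $W_j$ be this set. Otherwise let $W_j=W_{j-1}$. Put $W=W_m$.

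We claim that each $z=b_j\in X_+\setminus W$ has positive linking number with a point of $W_{j-1}$. We argue by induction on $j$. Let $z'$ be a parent of $z$, so that $z'\to_{W_{j-1}}z$. There are two cases.
\begin{itemize}
\item[-] If $z'\notin W_{j-1}$, then by induction $\ell(z',x)>0$ for some $x\in W_{j-1}$. Hence $\ell(z,x)>0$, by Lemma \ref{L:arrow} iii).
\item[-] If $z'\in W_{j-1}$, then $W_{j-1}\cup\{z\}$ is positive, by Lemma \ref{L:arrow} iv). It is not unlinked, so Lemma \ref{L:braids} ii) gives the claim.
\end{itemize}
By Lemma \ref{L:block} and the symmetric argument, every unlinked set containing $W$ has its actions in $[\A(y_-),\A(y_+)]$. Both bounds are attained on $W$, and they equal $-c(\bar H)$ and $c(H)$ by \eqref{E:carriers}. The points of $W$ have index $0$ or $2$. So Theorem \ref{T:Yan} provides the isotopy $I$.

Next, let $W'$ be maximal among the unlinked subsets of $X_+$. Since $X_+$ is positive, Lemma \ref{L:braids} ii) shows that $W'$ satisfies the hypothesis of Lemma \ref{L:block}. The rotation numbers on $W'$ are negative, so $W'$ lies in a member of $\mathrm{mnus}(H)$. Hence $\N(H)\le c(H)$.

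Finally, a nondegenerate $H$ is a limit of generic Hamiltonians with the same contractible orbits and indices. Along a subsequence the sets $W$ and $W'$ are constant. The bounds on the actions pass to the limit, and we conclude as above.
\end{proof}

\section{Examples}\label{S:examples}

The two examples below prove Proposition \ref{P:negative}. They are supported in disks, so they can be placed in $M$ or in the plane. We use three results of \cite{HLS}, valid in both settings. First, $c=\N$ on autonomous Hamiltonians. Second, $c(H_1+H_2)=\max(c(H_1),c(H_2))$ when $H_1$ and $H_2$ are supported in disjoint disks. Third, if $\N$ were continuous for the $C^\infty$ topology, it would be a formal spectral invariant in the sense of \cite{HLS}, and hence Lipschitz for the uniform norm.

In a Darboux disk, put $r=\pi|z|^2$. The Hamiltonian $h(r)$ turns the circle of level $r$ by $h'(r)$ full turns in unit time. When $h'(r)\in\mathbb Z$, the points of this circle have action $h(r)-rh'(r)$.

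Fix a small $\alpha>0$ and $0<\varepsilon<\alpha/10$. Choose $h$ supported in $[0,\alpha)$, with $-1<h'\le0$ and $h(0)>\alpha-\varepsilon$. Then $h(0)<\alpha$. The fixed points of $\phi^1_h$ are critical points with rotation number $\le0$. So $c(h)=\N(h)=h(0)$.

\begin{example}\label{Ex:N}(A Hamiltonian with $\N(H)<c(H)$)

Let $g(r)$ be equal to $-\varepsilon$ for $r\le\alpha$ and to $0$ for $r\ge2\alpha$, with $0\le g'\le1$ everywhere and $g'=1$ on an open annulus $U$. Let $\Delta\subset U$ be a round disk with center $x$ and area at most $\varepsilon$. Let $F$ be supported in $\Delta$ and radial about $x$, with a profile whose derivative lies in $[-\frac32,0]$ and equals $-\frac32$ at $x$. The values of $F$ and the actions of its orbits lie in $[0,\frac32\varepsilon]$. Put
\[H_t=h+g+F\circ\phi_g^{-t}.\]
On $U$ the isotopy is $R_t\circ\phi^t_F$, where $R_t$ is the rotation of angle $2\pi t$ about the origin. Outside $U$ it is the flow of $h+g$.

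The fixed points outside $\Delta\cup\{r\le\alpha\}$ have action $g-rg'\le0$. For the fixed points in $\Delta$, the loop $(R_t)$ adds $1$ to the rotation number, and it adds the constant $(g-r)|_U\le-\alpha$ to the action. So all orbits of positive action lie in the invariant disk $\{r\le\alpha\}$.

The point $x$ has rotation number $-\frac12$, so it belongs to some $X\in\mathrm{mnus}(H)$. Its orbit goes once around $\{r\le\alpha\}$, so $X$ contains no point of this disk. Therefore $\N(H)\le0$. On the other hand $\|H-h\|_\infty\le3\varepsilon$, so $c(H)\ge\alpha-4\varepsilon>0$.

As $\varepsilon$ is arbitrary and $\N(h)>\alpha-\varepsilon$, the function $\N$ is not Lipschitz for the uniform norm. So it is not continuous for the $C^\infty$ topology.
\end{example}

\begin{example}\label{Ex:L}(An autonomous Hamiltonian with $\mathcal L(H)<\gamma(H)$)

Take two disjoint disks of area $2\alpha$. Let $H_0$ be equal to $h$ on the first, to $-h$ on the second, and to $0$ elsewhere. Then $c(H_0)=c(-H_0)=h(0)$. On the second disk, choose $g(r)$ supported in $(\alpha,\alpha+\varepsilon)$, with $0\le g\le\varepsilon$, such that $g'(r_0)=-1$ for some $r_0$ and $-1<g'\le0$ for $r>r_0$. Put $H=H_0+g$. Then $\gamma(H)\ge2\alpha-4\varepsilon$.

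Let $x$ be a point of the circle $\{r=r_0\}$ in the second disk, and let $X$ be a maximal unlinked set containing $x$. The action of $x$ lies in $[\alpha,\alpha+2\varepsilon]$. Every other fixed point in $\{r\le r_0\}$ has linking number $-1$ with $x$, and is not in $X$. The remaining fixed points are critical points of $H$ with action in $[0,\alpha]$. Therefore
\[\mathcal L(H)\le\alpha+2\varepsilon<2\alpha-4\varepsilon\le\gamma(H).\]
\end{example}

\appendix

\section{Construction of the chain homotopy from branched covers}\label{S:appendix}

We prove Proposition \ref{P:homotopy}. The idea is the following. The operator $L\partial-\partial L$ counts pairs of Floer trajectories that meet at a point $(0,t)$. We open this point into a slit along $\{0\}\times S^1$, across which the two trajectories are exchanged. When the slit is a half circle, replacing it by the complementary half circle only exchanges the two outputs. This is the source of the symmetry $\tau B=B$.

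\subsection{The surfaces}

Let $Z=\mathbb R\times S^1$. Take two copies $Z_1^-,Z_2^-$ of $(-\infty,0]\times S^1$, the \emph{inputs}, and two copies $Z_1^+,Z_2^+$ of $[0,\infty)\times S^1$, the \emph{outputs}. Let $t\in S^1$ and $0<\lambda\le\frac12$. Glue $Z_i^-$ to $Z_{3-i}^+$ along the arc $\{0\}\times[t-\frac\lambda2,t+\frac\lambda2]$, and to $Z_i^+$ along the complementary arc. The result $S_{t,\lambda}$ is a sphere with four cylindrical ends. The projection $\pi:S_{t,\lambda}\to Z$ is a holomorphic double cover, branched at the ends of the arc.

In a holomorphic coordinate $\zeta$ centered at $(0,t)$, this cover has the equation
\[(\eta-\zeta)(\eta+\zeta)=\lambda^2/4 .\]
So, as $\lambda\to0$, the surfaces $S_{t,\lambda}$ are the standard smoothings of the nodal surface $S_{t,0}$ formed by two copies of $Z$ joined at $(0,t)$. For $-1\le\lambda<0$ we put $S_{t,\lambda}=S_{t,0}$. This part of the family only serves to deform the Floer data.

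Exchanging $Z_1^+$ and $Z_2^+$ defines an isomorphism
\begin{equation}\label{E:swap}
S_{t,1/2}\cong S_{t+1/2,\,1/2}
\end{equation}
that commutes with $\pi$, preserves the inputs and exchanges the outputs.

\subsection{The Floer data}

Let $(\psi_r)_{r\in[0,1]}$ be a Hamiltonian isotopy from the identity to a map $\psi$. Let $\nu:\mathbb R\to[0,1]$ have compact support and equal $1$ near $0$. We consider families of Floer data on the surfaces $S_{t,\lambda}$, for $(t,\lambda)\in S^1\times[-1,\frac12]$, subject to three conditions.
\begin{itemize}
\item[a)] For $\lambda=-1$, the first cylinder carries $(H_t\,dt,J_t)$. The second carries the image of these data under $(s,t,p)\mapsto(s,t,\psi_{\nu(s)}(p))$.
\item[b)] For $\lambda$ close to $0$, over a fixed small disk around $(0,t)$, one has $K=\pi^*(H_t\,dt)$, and $J$ is the pullback of a family that is parallel for the flat connection $H_t\,dt$. In a flat trivialization the equation there is the ordinary Cauchy--Riemann equation.
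\item[c)] For $\lambda=\frac12$, the data are invariant under \eqref{E:swap}.
\end{itemize}
Fix a reference family in which $\psi_r$ is the identity and $K=\pi^*(H_t\,dt)$ everywhere. Its curvature is zero.

There are regular families satisfying a), b), c) arbitrarily $C^\infty$-close to the reference family. Indeed, for $\lambda=-1$ a solution amounts to a triple $(t,u_1,u_2)$, where $u_1,u_2$ are Floer trajectories and
\begin{equation}\label{E:match}
u_1(0,t)=\psi(u_2(0,t)).
\end{equation}
By Sard's theorem, this condition is transverse for a generic $\psi$ close to the identity. For $\lambda=\frac12$, the involution $t\mapsto t+\frac12$ acts freely on the parameters, so c) does not obstruct transversality. On this circle, on the circle $\lambda=0$, and then on the remaining parameters, regularity is obtained as usual by perturbing $K$ on each component, away from the node and the ends \cite[Sections 8 and 9]{Se1}.

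Let $\mathcal M(x,y;x',y')$ be the space of triples $(t,\lambda,u)$, where $u$ is a solution on $S_{t,\lambda}$ with inputs $x,y\in\Orb$ and outputs $x',y'\in\Orb$. Its dimension is $\mu(x)+\mu(y)-\mu(x')-\mu(y')$. We define $Q$ by the signed count of these spaces in dimension zero. We define $D$ and $B$ by counting the rigid solutions over the circles $\lambda=-1$ and $\lambda=\frac12$ respectively.

\subsection{Proof of Proposition \ref{P:homotopy}}

Consider a space $\mathcal M$ of dimension one. There is no bubbling, since $\pi_2(M)=0$. By b), the gluing theorem at an interior node \cite[Chapters 10 and 12]{MS} applies. It shows that the parts $\lambda\le0$ and $\lambda>0$ fit together along $\lambda=0$. The remaining ends of $\mathcal M$ are the solutions over the two boundary circles, and the configurations in which a Floer trajectory has broken off at an input or an output. With coherent orientations we obtain
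\begin{equation}\label{E:ends}
D=\pm\,\partial Q\pm Q\partial\pm B .
\end{equation}

\emph{The operator $D$.} By transversality, \eqref{E:match} has no solution with $u_1$ and $u_2$ both independent of $s$. So $\ell(x,\psi\circ y)$ is defined for all $x,y\in\Orb$, and we put
\[L(x\otimes y)=\ell(x,\psi\circ y)\,x\otimes y .\]
This gives i) when $\psi$ is close to the identity. A rigid solution of \eqref{E:match} consists of a Floer trajectory $(u_1,u_2)$ of index one in $M\times M$, taken modulo translation, together with a coincidence $(s,t)$ of $u_1$ and $\psi\circ u_2$. Its sign is the sign of the trajectory times the degree of the coincidence, up to an overall convention. If the trajectory goes from $(x,y)$ to $(x',y')$, these degrees add up to $\ell(x',\psi\circ y')-\ell(x,\psi\circ y)$. Hence $D=\pm(L\partial-\partial L)$, and \eqref{E:ends} becomes \eqref{E:homotopy}.

\emph{The operator $B$.} By c), the isomorphism \eqref{E:swap} gives a bijection between the solutions over $\lambda=\frac12$ with outputs $(x',y')$ and those with outputs $(y',x')$, for the same inputs. The translation $t\mapsto t+\frac12$ preserves the orientation of the circle of parameters. Exchanging the two ends changes the coherent orientation by the sign $(-1)^{\mu(x')\mu(y')}$. So $\tau B=B$, which is iii).

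\emph{The operator $Q$.} Closing a solution $u$ with four cappings produces one or two spheres, on which $\omega$ has zero integral. So the energy of $u$ is
\[\frac12\int|du-X_K(u)|^2=\A(x)+\A(y)-\A(x')-\A(y')+e(u),\]
where $e(u)$ is the integral of the curvature of $K$ along $u$. The term $e(u)$ tends to zero uniformly as the data tend to the reference family. Since $\Orb$ is finite, $Q$ does not increase the action when the data are close enough to that family.

Suppose that the strict inequality in ii) fails for a sequence of data tending to the reference family. Then there are fixed inputs $x\ne y$ and solutions $u_n$ whose energies tend to zero. No breaking can occur, so a subsequence converges to a solution $u$ of zero energy for the reference data, on a smooth or nodal surface $S_{t,\lambda}$, with inputs $x$ and $y$. Such a solution is a parallel section for the flat connection $\pi^*(H_t\,dt)$. Regard $x$ as a map $Z\to M$ independent of $s$. Then $x\circ\pi$ is also a parallel section, and it agrees with $u$ on the first input end. The surface is connected, and in the nodal case $\pi$ takes the same value on both branches of the node. So $u=x\circ\pi$ everywhere. This gives $y=x$, a contradiction, and ii) is proved. \qed

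\end{document}
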